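# Variation of entropy forces generic homoclinic tangencies and SRB measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every $C^\infty$ one-parameter family of surface diffeomorphisms with non-constant topological entropy contains a quadratic homoclinic tangency that unfolds generically within the family. No genericity, analyticity or eigenvalue condition is assumed. Consequently, every dissipative family with non-constant entropy has strange attractors with SRB measures for a positive-measure set of parameters. We give applications to the Hénon family at every dissipative Jacobian and to the Rössler system at its classical parameters.

## 1. Introduction

A generically unfolding quadratic homoclinic tangency of a dissipative saddle produces strange attractors with Sinai–Ruelle–Bowen (SRB) measures [MV, BY, BV, WY]. To apply this theory to a given family, one has to find such a tangency in it. This has been done by computer for particular systems [AM, WZ], most recently by Caby [Ca] for the Rössler flow. We show that such tangencies are unavoidable as soon as the entropy changes.

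Throughout, smooth means $C^\infty$. Let $(f_t)_{t\in I}$ be a smooth family of diffeomorphisms of a closed surface $M$, where $I$ is an interval. Fix a compact set $D\subset M$ such that, for every $t$:

- no orbit leaves $D$ and later returns to it;
- the set $\Lambda_t=\bigcap_{n\in\mathbb Z}f_t^n(D)$ lies in $\operatorname{int}D$.

The main examples are $D=M$ and trapping regions, that is, $f_t(D)\subset\operatorname{int}D$. Put $h(t)=h_{\rm top}(f_t|\Lambda_t)$, with $h(t)=0$ if $\Lambda_t$ is empty.

A periodic saddle $p_t$ has a **generic tangency** at $t_*$ if, in local coordinates, pieces of $W^u(p_t)$ and $W^s(p_t)$ are graphs whose difference $g(x,t)$ satisfies
$$g=g_x=0,\qquad g_{xx}\ne0,\qquad g_t\neq0$$
at some point $(x_*,t_*)$.

**Theorem A.** *If $h$ is not constant on $I$, then for some $t\in I$ a periodic saddle in $\Lambda_t$ has a generic tangency.*

A saddle is *dissipative* if the product of its eigenvalues has modulus less than one.

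**Theorem B.** *Suppose that $h$ is not constant on $I$ and that all periodic saddles in the sets $\Lambda_t$ are dissipative. Then:*

1. *For a set of $t\in I$ of positive Lebesgue measure, $\Lambda_t$ contains a Hénon-like strange attractor carrying an ergodic SRB measure whose basin has positive area.*
2. *For a residual set of $t$ in some subinterval of $I$, the map $f_t$ has infinitely many sinks.*

Both theorems apply to every subinterval, and hence near every parameter at which $h$ is not locally constant. Joining two nearby diffeomorphisms by a short smooth path gives the following consequence.

**Corollary C.** *If $h_{\rm top}$ is not locally constant at $f\in\mathrm{Diff}^\infty(M)$, then $f$ is a $C^\infty$ limit of diffeomorphisms with quadratic homoclinic tangencies. In particular, this holds on the whole boundary of the set of zero-entropy diffeomorphisms. The same is true within the area-preserving diffeomorphisms.*

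### Previous results

Palis's conjecture predicts that homoclinic tangencies account for the failure of hyperbolicity on surfaces, in every $C^r$ topology. Pujals and Sambarino [PS] proved that a smooth surface diffeomorphism at which entropy is not locally constant is a $C^1$ limit of diffeomorphisms with tangencies. Theorem A gives this in the $C^\infty$ topology, and without leaving the given family.

Takens [Ta] obtained generic tangencies from topologically inevitable ones in real-analytic families, under a non-degeneracy condition on the eigenvalues. Dujardin [Du] proved a holomorphic version in the absence of persistent resonances. Robinson [Ro] and Davis [Da] obtained sinks from degenerate tangencies, assuming analyticity and linearizability respectively. Here infinitely flat tangencies and persistent resonances are allowed, including the resonance present in every area-preserving family.

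The converse of Theorem A is false [BT]. As in [Ca], the attractors in Theorem B are the small ones created near tangencies, and we do not decide whether any prescribed parameter has an SRB measure.

### Outline

In §4 we count the passages of an unstable curve between two stable arcs. A change of entropy changes this count, so some curve of homoclinic points turns back in the parameter. We call this a *fold*. The argument borrows from Collins's trellises [Co], and from the quadrilaterals and dynamical Sard lemma of Buzzi, Crovisier and Sarig [BCS].

In §5 we show that folds cannot all be degenerate. If they were, the slopes of $W^u$ along $W^s$ would be interpolated by solutions of a third-order differential inequality. Three slopes would then bound any fourth, whereas a fold creates arbitrarily steep slopes. The use of slopes to lower the order of a tangency goes back to Takens.

## 2. Unstable leaves

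We use the following interpolation inequality. For a family of functions on a box that is bounded in every $C^r$,
$$\|g\|_{C^r}\le C_{r,\varepsilon}\|g\|_{C^0}^{1-\varepsilon}.\tag{1}$$

Let $p_t$ be a fixed saddle with positive eigenvalues, for $t$ in a small compact interval $J$. Choose small charts $V=[-1,1]^2$, depending smoothly on $t$, in which
$$p_t=0,\qquad W^u_{\rm loc}=\{y=0\},\qquad W^s_{\rm loc}=\{x=0\}.$$

A **branch** is a restriction $F$ of an iterate of $f_t$ that has Shilnikov's cross form
$$F\big(A(x,y,t),\,y\big)=\big(x,\,B(x,y,t)\big).$$
Here $A,B:V\times J\to(-1,1)$ are smooth, and $|A_x|+|A_y|$ and $|B_x|+|B_y|$ are at most some $\theta<1$. Since $F$ is a diffeomorphism, $A_xB_y\neq0$. Differentiation gives
$$DF\big[(1,0)+r\,(A_y,1)\big]=A_x^{-1}\,\big(1,\;B_x+r\,A_xB_y\big),\qquad r\in\mathbb R.\tag{2}$$

The local map at $p_t$ is a branch $F_0$. Suppose that $q_1,\dots,q_s\in\{0\}\times(-1,1)$ are transverse homoclinic points. Take $N$ large, then $N'$ large, then $J$ small. The Smale–Birkhoff construction [PT, Ch. 2] gives branches $F_1,\dots,F_s$ of $f_t^{N+N'}$. The branch $F_i$ maps a thin vertical strip through $f^{-N'}(q_i)$ onto a thin horizontal strip through $f^N(q_i)$. The latter strip is disjoint from $\{y=0\}$.

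For a word $w=w_1\cdots w_m$ in $\{0,\dots,s\}$, put $F_w=F_{w_1}\circ\cdots\circ F_{w_m}$ and $|w|=m$.

**Lemma 1.** *Each $F_w$ is a branch. Its functions $A_w,B_w$ have the following properties, with constants independent of $w$.*

(a) *They are bounded in every $C^r$. As $j\to\infty$, the functions $B_{0^jw}$ and $A_{w0^j}$ tend to $0$ in $C^\infty$, uniformly in $w$.*

(b) *For every infinite sequence $\alpha$, the functions $B_{\alpha_1\cdots\alpha_m}$ converge in $C^\infty$ to a function $Y_\alpha(x,t)$. The map $\alpha\mapsto Y_\alpha$ is continuous into $C^\infty$.*

(c) *For some $\kappa>0$, we have $|\partial_xA_w\,\partial_yB_w|\ge\kappa^{|w|}$ and $\kappa^{|w|}\le|\partial_yB_w|\le C\theta^{|w|}$.*

(d) *The oscillation of $\log|\partial_yB_w|$ on $V\times J$ is at most $C+C|w||J|$.*

*Proof.* Set $x_0=x$, $y_m=y$ and $\xi_j=(x_{j-1},y_j)$. The orbit equations are
$$x_j=A_{w_j}(\xi_j,t),\qquad y_{j-1}=B_{w_j}(\xi_j,t)\qquad(1\le j\le m).$$
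They form the fixed-point equation of a $\theta$-contraction in the supremum norm. Its derivatives of each order are bounded independently of $w$. The implicit function theorem gives uniform $C^r$ bounds on all $x_j,y_j$, including $A_w=x_m$ and $B_w=y_0$.

Each $\xi_j$ is a $\theta$-Lipschitz function of its neighbours. It therefore has Lipschitz constant at most $\theta^{j-1}$ in $x$ and $\theta^{m-j}$ in $y$. Moreover, $|A_0|\le\theta|x|$ and $|B_0|\le\theta|y|$. Together with (1), these facts give (a), (b) and the upper bound in (c).

For a word $v$ and a letter $i$, define $\eta$ by $\eta=B_i(A_v(x,\eta,t),y,t)$. Then
$$A_{vi}=A_i(A_v(x,\eta,t),y,t),\qquad B_{vi}=B_v(x,\eta,t).$$
Put $e=1-\partial_xB_i\,\partial_yA_v\in[1-\theta^2,1+\theta^2]$. Then $\partial_y\eta=\partial_yB_i/e$, and
$$\begin{aligned}
\partial_xA_{vi}&=\partial_xA_v\,\partial_xA_i/e,\qquad
\partial_yB_{vi}=\partial_yB_v\,\partial_yB_i/e,\\
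\partial_xB_{vi}&=\partial_xB_v+\partial_xA_v\,\partial_yB_v\,\partial_xB_i/e.
\end{aligned}\tag{3}$$
This gives the lower bounds in (c).

By (3), $\log|\partial_yB_w|$ is a sum of $m$ terms, each with bounded $t$-derivative. The $j$th term is a Lipschitz function of $\xi_j$ and of $\partial_yA_{w_1\cdots w_{j-1}}(x,y_j,t)$. When $x$ varies, the function $A_{w_1\cdots w_{j-1}}(x,\cdot,t)$ varies by $O(\theta^j)$ in $C^0$, hence by $O(\theta^{j/2})$ in $C^1$. So the $j$th term oscillates by $O(\theta^{j/2}+\theta^{m-j})$ in $(x,y)$. Summing proves (d). ∎

We call the graph of $Y_\alpha$ the **leaf** $\alpha$. If $\alpha$ ends in $0^\infty$, the leaf lies in $W^u(p_t)$. In particular, $Y_{0^\infty}=0$.

Choose $m_0$ so that $B_{0^{m_0}}$ and $B_1$ have disjoint ranges. Let $\mathcal A$ be the Cantor set of infinite concatenations of the two words $0^{m_0}$ and $1$. Sequences ending in $0^\infty$ are dense in $\mathcal A$. Put $d(\alpha,\beta)=\sup|Y_\alpha-Y_\beta|$.

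**Lemma 2.** *If $J$ is small enough, every non-empty open subset of $(\mathcal A,d)$ has positive Hausdorff dimension, and*
$$\|Y_\alpha-Y_\beta\|_{C^r}\le C_r\,d(\alpha,\beta)^{3/4},\qquad \inf|Y_\alpha-Y_\beta|\ge c\,d(\alpha,\beta)^{5/4}.\tag{4}$$

*Proof.* The first inequality is (1). Let $w$ be the common initial concatenation of $\alpha\neq\beta$. Then
$$Y_\alpha(x,t)-Y_\beta(x,t)=B_w(x,y,t)-B_w(x,y',t),$$
where $y$ and $y'$ lie in the two disjoint ranges. Thus $|Y_\alpha-Y_\beta|$ is everywhere comparable to a value of $|\partial_yB_w|$.

By Lemma 1, $c\kappa^{|w|}\le d\le C\theta^{|w|}$ and $\inf|Y_\alpha-Y_\beta|\ge c\,e^{-C|w||J|}d$. For small $J$ this gives the second inequality. The lower bound on $d$ shows that the uniform Bernoulli measure gives mass $O(\rho^\delta)$ to balls of radius $\rho$, for some $\delta>0$. This proves the dimension statement. ∎

## 3. A Sard lemma

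The next lemma is a variant of the dynamical Sard lemma of [BCS], adapted to leaves that depend on a parameter.

**Lemma 3.** *Let $(\mathcal B,d)$ be a separable metric space and $U\subset\mathbb R^k$ an open ball. For each $\alpha\in\mathcal B$, let $g_\alpha\in C^\infty(U)$ and $z_\alpha\in U$ satisfy $g_\alpha(z_\alpha)=0$ and $\nabla g_\alpha(z_\alpha)=0$. Suppose that, for all $r,\alpha,\beta$,*
$$\|g_\alpha\|_{C^r}\le C_r,\qquad\|g_\alpha-g_\beta\|_{C^r}\le C_r\,d(\alpha,\beta)^{3/4},\qquad |g_\alpha(z_\beta)|\ge c\,d(\alpha,\beta)^{5/4}.$$
*Then $\dim_H\mathcal B=0$.*

*Proof.* We use induction on $k$. For $k=0$, the last inequality shows that $\mathcal B$ has at most one point.

First consider the set of $\alpha$ for which $g_\alpha$ vanishes to infinite order at $z_\alpha$. On this set, Taylor's formula gives $d(\alpha,\beta)^{5/4}\le C_r'|z_\alpha-z_\beta|^r$ for every $r$. Its dimension is at most $5k/(4r)$ for every $r$, and hence is zero.

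For any other $\alpha$, some derivative $\partial^\mu g_\alpha$ vanishes at $z_\alpha$ with non-zero gradient. By separability and the implicit function theorem, these $\alpha$ split into countably many pieces with the following properties. On each piece, $\mu$ is fixed and the hypersurface $\{\partial^\mu g_\alpha=0\}$ has a graph parametrization $\gamma_\alpha$ over a fixed ball in $\mathbb R^{k-1}$. The maps $\gamma_\alpha$ are bounded in every $C^r$, and
$$z_\alpha=\gamma_\alpha(u_\alpha)\ \text{ for some }u_\alpha,\qquad \|\gamma_\alpha-\gamma_\beta\|_{C^r}\le C_r'\,d^{3/4}.$$

Put $\tilde g_\alpha=g_\alpha\circ\gamma_\alpha$. Since $\nabla g_\beta(z_\beta)=0$, we have $|\nabla g_\alpha(z_\beta)|\le Cd^{3/4}$. Therefore
$$\tilde g_\alpha(u_\beta)=g_\alpha(z_\beta)+O(d^{3/2}).$$
As $3/2>5/4$, the data $(\tilde g_\alpha,u_\alpha)$ satisfy the hypotheses in dimension $k-1$ on subpieces of small diameter. The induction hypothesis finishes the proof. ∎

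We will use two consequences.

**(S1)** *The critical values of a smooth function $\psi$ on an interval form a set of dimension zero.* Apply the lemma to $g_s=\psi-s$.

**(S2)** *Let $\Sigma$ be a smooth surface in $\operatorname{int}(V\times J)$. The set of $\alpha\in\mathcal A$ for which the surface $y=Y_\alpha(x,t)$ is somewhere tangent to $\Sigma$ has dimension zero.* The possible points of tangency are covered by countably many graphs $y=G(x,t)$ contained in $\Sigma$. Apply the lemma to $g_\alpha=Y_\alpha-G$, using (4).

## 4. A change of entropy creates a fold

Consider the immersed surfaces
$$\mathcal W^{u}=\bigcup_tW^{u}(p_t)\times\{t\},\qquad \mathcal W^{s}=\bigcup_tW^{s}(p_t)\times\{t\}.$$
Where two sheets meet transversally, their intersection is a smooth curve $Z$. Critical points of $t|_Z$ correspond to homoclinic tangencies. Near such a point, in the notation of §1, we have $g_t\ne0$, and $Z$ is a graph $t=\psi(x)$. At the point itself, $\psi''=-g_{xx}/g_t$. Thus generic tangencies are exactly the non-degenerate critical points of $t|_Z$.

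**Definition.** A **fold** is a compact arc $Z$ of transverse intersection of $\mathcal W^u$ and $\mathcal W^s$ on which $t$, or $-t$, attains its maximum at neither endpoint. The points where this maximum is attained are its **tips**. The value of $t$ there is its **parameter**. The **order** of a tip is the order of vanishing of $t-t_{\rm tip}$ along $Z$.

Orders lie in $\{2,4,6,\dots,\infty\}$, and a tip of order $2$ is a generic tangency. These notions are invariant under iteration and under replacing $f_t$ by $f_t^{-1}$.

We need three known facts about entropy. By a horseshoe we mean an infinite, transitive, locally maximal hyperbolic set.

**(E1)** *The function $h$ is continuous. If $h(t)>0$, then $\Lambda_t$ carries an ergodic measure of entropy $h(t)$.* This follows from upper semicontinuity of $(f,\mu)\mapsto h_\mu(f)$ in the $C^\infty$ topology [Ne] and from Katok's approximation of entropy by horseshoes [Ka].

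**(E2)** *If $h(t)>0$, some saddle $p(t)\in\Lambda_t$ belongs to horseshoes of entropy arbitrarily close to $h(t)$.* Indeed, Katok's horseshoes for the measure in (E1) are homoclinically related to that measure, hence to each other [BCS, §2]. Two related horseshoes lie in a common one.

**(E3)** *For every smooth compact arc $\gamma\subset D$,*
$$\limsup_{n\to\infty}\tfrac1n\log\operatorname{length}\big(f_t^n(\gamma)\cap D\big)\le h(t).$$
This is Yomdin's theorem [Yo] in its local form. The orbit segments concerned stay in $D$, so they are covered by at most $e^{n(h(t)+o(1))}$ Bowen balls of any fixed radius. The growth rate of length within such balls tends to zero with the radius.

**Proposition 4.** *If $h$ is not constant, some saddle $p_t\in\Lambda_t$ has a fold. At the parameter of this fold, $p_t$ also has a transverse homoclinic point.*

*Proof.*

**Step 1: choice of a saddle.** Let $p\in\Lambda_t$ be a periodic saddle with a transverse homoclinic point. Pass to an iterate that fixes $p$ and has positive eigenvalues there. On a small interval $J$ around $t$, choose the following objects, depending smoothly on the parameter:

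- a chart $V\subset\operatorname{int}D$ and leaves $\mathcal A$ as in Lemma 2;
- three distinct leaves in $\mathcal A$ that lie in $W^u(p_t)$;
- two disjoint, nearly vertical arcs $S_{1,t},S_{2,t}\subset W^s(p_t)\cap\operatorname{int}V$ that avoid $p_t$, have their endpoints on the outer two leaves, and cross the middle leaf transversally;
- the segment $\gamma_t=X_t\times\{0\}\subset\operatorname{int}V$ joining a transverse homoclinic point to its second iterate.

The stable arcs exist by the inclination lemma. The segment $\gamma_t$ avoids $p_t$ and has a transverse homoclinic point in its interior.

Countably many such choices cover all pairs $(t,p)$ with $t\in\operatorname{int}I$. By (E1), $h$ takes uncountably many positive values. Hence a single choice covers two pairs $(t_0,p(t_0))$ and $(t_1,p(t_1))$ from (E2), with $t_0,t_1\in\operatorname{int}J$ and $h(t_0)<h(t_1)$. Replace $f_t$ by the corresponding iterate. Reversing the parameter if necessary, assume $t_0<t_1$.

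**Step 2: many crossings at $t_1$.** By (E2), the fixed point $p_{t_1}$ lies in a mixing horseshoe $\Omega$ whose entropy exceeds some number $H>h(t_0)$. Fix a small $\varepsilon>0$. For any $\delta>0$ and all large $n$, there are at least $e^{nH}$ points $z\in\Omega$ that are $(n,3\varepsilon)$-separated and for which both $z$ and $f^n(z)$ are $\delta$-close to $p$.

By the inclination lemma, a fixed iterate of $\gamma_{t_1}$ contains an arc $C^1$-close to $W^u_{\rm loc}(p)$. This arc crosses the local stable manifolds of all these points $z$. For each $z$, it has a subarc that $\varepsilon$-shadows $z$ for $n$ steps, and whose $n$th image is $C^1$-close to a local unstable manifold of $p$ of fixed size. These subarcs are disjoint.

If $\delta$ is small, a fixed further iterate of each image contains an arc close to the middle leaf. So, for all large $n$,
$$f_{t_1}^n(\gamma_{t_1})\text{ has at least }c\,e^{nH}\text{ disjoint subarcs crossing both }S_1\text{ and }S_2\text{ transversally.}\tag{5}$$

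**Step 3: no boundary crossings.** For large $n$ and all $t\in J$,
$$f_t^n(\partial\gamma_t)\cap S_{i,t}=\emptyset,\qquad f_t^n(\gamma_t)\cap\partial S_{i,t}=\emptyset.\tag{6}$$
Indeed, $f_t^n(\partial\gamma_t)$ and $f_t^{-n}(\partial S_{i,t})$ converge uniformly to $p_t$, which lies on neither $S_{i,t}$ nor $\gamma_t$.

**Step 4: transversality.** Fix a large $n$. Let $\gamma_{\alpha,t}$ be the graph of $Y_\alpha(\cdot,t)$ over $X_t$. Consider the $\alpha\in\mathcal A$ for which the surface swept out by $\gamma_{\alpha,t}$, $t\in[t_0,t_1]$, is somewhere tangent to
$$\Sigma=\{(z,t):f_t^n(z)\in S_{1,t}\cup S_{2,t}\}.$$
They form a closed set, which is nowhere dense by (S2) and Lemma 2.

Choose $\alpha$ outside this set, ending in $0^\infty$, and so close to $0^\infty$ that (5) and (6) hold for $\gamma_{\alpha,t}$. Then $\gamma_{\alpha,t}\subset W^u(p_t)$. Put
$$Z=\{(x,t):t\in[t_0,t_1],\ x\in X_t,\ f_t^n(x,Y_\alpha(x,t))\in S_{1,t}\cup S_{2,t}\}.$$
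Choose regular values $t_0'<t_1'$ of $t|_Z$ very close to $t_0,t_1$, and restrict $Z$ to $[t_0',t_1']$. By (6), $Z$ is a compact one-manifold. Its boundary is its intersection with the two lines $t=t_0'$ and $t=t_1'$.

**Step 5: counting.** Suppose that there is no fold. Then $Z$ contains no circle, and no arc with both ends on the same line. Its components are therefore disjoint arcs joining the two lines, and they meet both lines in the same order.

Label each component $1$ or $2$ according to the stable arc it corresponds to. The sequences of labels on the two lines coincide. In particular, they have the same number of changes of label.

At $t_1'$, this number is at least $ce^{nH}$, by (5). On the other hand, each change of label requires a definite length of curve inside $V$. Since $V\subset\operatorname{int}D$, if $\alpha$ and $t_0'$ were chosen close enough to $0^\infty$ and $t_0$, the number at $t_0'$ is at most
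$$C\big(1+\operatorname{length}(f_{t_0}^n(\gamma_{t_0})\cap D)\big).$$
The constants $c$ and $C$ do not depend on $n$. For large $n$ this contradicts (E3). ∎

## 5. Folds produce generic tangencies

Theorem A follows from Proposition 4 and the next result.

**Proposition 5.** *Suppose that $p_t$ has a fold with parameter $t_0$, and that $p_{t_0}$ has a transverse homoclinic point. Then $p_t$ has generic tangencies at parameters arbitrarily close to $t_0$.*

### 5.1. Two elementary lemmas

For $R\in C^3[-1,1]$, put
$$K(R)=\sup\frac{|R'''|}{1+|R|+|R'|+|R''|}.$$
A triple of functions $(a,b,\varphi)$, with $\varphi:[-1,1]\to[-1,1]$, acts by
$$R\mapsto\tilde R=a\cdot(R\circ\varphi)+b.$$

**Lemma 6.** *Let $\mathcal N$ be a $C^3$-bounded set of triples on which $|a|$ and $|\varphi'|$ are bounded away from zero.*

(a) *Every triple in $\mathcal N$ satisfies $K(\tilde R)\le C(1+K(R))$.*

(b) *Suppose also that $|\varphi'|\le\vartheta$ and $|a\varphi'^3|\le\vartheta$ on $\mathcal N$, where $\vartheta<1$. There are constants $K_0,C$ and $\rho<1$ such that applying any $j$ triples from $\mathcal N$ to $R$ gives a function with $K\le K_0/2+C\rho^jK(R)$.*

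*Proof.* Put $z=(1,R,R',R'')\circ\varphi$. Then $(1,\tilde R,\tilde R',\tilde R'')=Lz$, where $L$ is a bounded lower triangular matrix with diagonal $(1,a,a\varphi',a\varphi'^2)$. Also
$$\tilde R'''=a\varphi'^3\,(R'''\circ\varphi)+O(\|z\|).$$
Since $L^{-1}$ is bounded, (a) follows.

For (b), let $m$ be the least modulus of a diagonal entry at the point considered. Then $m$ is bounded away from zero, and $|a\varphi'^3|\le\vartheta m$. In the norm $\|z\|_\varepsilon=\max_i\varepsilon^i|z_i|$ we have $\|Lz\|_\varepsilon\ge(m-C\varepsilon)\|z\|_\varepsilon$.

Define $K_\varepsilon$ like $K$, with this norm in the denominator. For a fixed small $\varepsilon$ we obtain $K_\varepsilon(\tilde R)\le\rho K_\varepsilon(R)+C$ with $\rho<1$. Iterate, and use that $K_\varepsilon$ and $K$ are comparable. ∎

**Lemma 7.** *Let $K(R)\le K_0$, where $K_0\ge1$, and put $\ell=1/(12K_0)$. If $y_1,y_2,y_3\in[-\ell,\ell]$ are distinct, then*
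$$\sup_{[-\ell,\ell]}|R|\le C\big(1+\max_i|R(y_i)|\big),$$
*where $C$ depends only on a lower bound for the distances between the $y_i$.*

*Proof.* Write $\|E\|=\sup|E|+\sup|E'|+\sup|E''|$, with suprema over $[-\ell,\ell]$. Let $Q$ be the quadratic polynomial interpolating $R$ at the $y_i$, and put $E=R-Q$. Each of $E,E',E''$ vanishes somewhere, so
$$\|E\|\le6\ell\sup|R'''|\le\tfrac12\big(1+\|Q\|+\|E\|\big).$$
Hence $\|R\|\le1+2\|Q\|$. ∎

### 5.2. Normal form of a fold

Reverse the parameter if necessary, so that the tips are maxima. Shrink the fold to a small neighbourhood of one component of its set of tips, and iterate it backwards into $W^u_{\rm loc}$. It becomes
$$\{(x,0,\psi(x)):x\in X\},$$
where $X\subset(-1,1)$ is a compact interval and $\psi<\max\psi$ on $\partial X$.

The stable sheet is a graph $y=G(x,t)$ over $X\times J$, with $G_t\ne0$ and $\psi(X)\subset\operatorname{int}J$. We may take $J$ as small as we like, provided that we then shrink $X$.

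If $\alpha$ begins with many zeros, the equation $Y_\alpha=G$ defines a function $t=\psi_\alpha(x)$ that is $C^\infty$-close to $\psi$. If $\alpha$ also ends in $0^\infty$, the graph of $\psi_\alpha$ is again a fold of $p_t$. Along it,
$$\partial_xY_\alpha-G_x=(G_t-\partial_tY_\alpha)\,\psi_\alpha',\tag{7}$$
and the factor $G_t-\partial_tY_\alpha$ is bounded and bounded away from zero.

### 5.3. Proof of Proposition 5

Suppose that there are no generic tangencies of $p_t$ for $t$ near $t_0$. Pass to an iterate, and replace $f_t$ by its inverse if necessary. We may then assume that $p_{t_0}$ is fixed, with eigenvalues $0<\lambda<1<\sigma$ and $\lambda\sigma\le1$.

**Step 1: constants determined by the saddle.** Choose the chart and a compact interval $I_0$ around $t_0$ so small that, for all $n$,
$$|\partial_yB_0|\le\lambda^{0.9},\qquad|\partial_xA_0|\ge\lambda^{1.1},\qquad|\partial_xA_{0^n}\,\partial_yB_{0^n}|\ge\lambda^{2.2n}.\tag{8}$$
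This is possible by (3), because $F_0$ is $C^1$-close to its linear part.

Consider the triples of functions of $y$ given by
$$\left(\frac1{\partial_xA_0\,\partial_yB_0},\ \frac{-\partial_xB_0}{\partial_xA_0\,\partial_yB_0},\ B_0\right)(0,y,t),\qquad t\in I_0.\tag{9}$$
They satisfy $|\varphi'|\le\lambda^{0.9}$ and $|a\varphi'^3|\le\lambda^{0.7}$. Fix a small $C^3$-neighbourhood $\mathcal N$ of this set of triples. Let $K_0\geq1$ and $\ell$ be given by Lemmas 6(b) and 7.

Choose three distinct transverse homoclinic points $q_1,q_2,q_3\in\{0\}\times(-\ell,\ell)$. Shrink $I_0$ so that they persist. Let $s_i(t)$ be the slope $dy/dx$ of $W^u(p_t)$ at $q_i(t)$. By Lemma 7, there is a constant $H$ with the following property.

> **(∗)** Let $t\in I_0$ and $K(R)\le K_0$. If $(y_i,R(y_i))$ is sufficiently close to $(y(q_i(t)),s_i(t))$ for $i=1,2,3$, then $|R|\le H$ on $[-\ell,\ell]$.

The constants $K_0$, $\ell$ and $H$ are now fixed.

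**Step 2: a steep fourth point.** We find an open interval $I_1\subset I_0$ with two properties. It contains the parameter of a fold, and for all $t\in I_1$ there is a transverse homoclinic point $q_4(t)\in\{0\}\times(-\ell,\ell)$ whose slope satisfies
$$|s_4(t)|>H+1.\tag{10}$$

Put the given fold in normal form, and use the leaves of Lemma 2 that begin with many zeros. Let $t_\alpha=\max\psi_\alpha$. For $\alpha\ne\beta$, the difference $\psi_\alpha-\psi_\beta$ has constant sign, and (4) gives
$$|t_\alpha-t_\beta|\ge c\,d(\alpha,\beta)^{5/4}.$$
So the values $t_\alpha$, for $\alpha$ in any non-empty open set, form a set of positive dimension.

Choose $\alpha,\beta$ very close to $0^\infty$, both ending in $0^\infty$, with $t_\alpha<t_\beta$. By (S1), the critical values of $\psi_\beta$ form a compact set of dimension zero. After a small change of $\alpha$, still ending in $0^\infty$, the number $t_\alpha$ is therefore a regular value of $\psi_\beta$.

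By the intermediate value theorem, $\psi_\beta(x)=t_\alpha$ for some $x$. As $\alpha,\beta\to0^\infty$, such points $x$ approach the set of maxima of $\psi$. Hence $\psi_\beta'(x)$ is non-zero and as small as we wish. By (7), at the fold parameter $t_\alpha$ the leaf $\beta$ crosses the graph of $G$ transversally, at an arbitrarily small angle.

A fixed iterate of $f_t$ maps the graph of $G$ into $\{0\}\times(-\ell,\ell)$, and changes small angles by a bounded factor. The image of our intersection point therefore satisfies (10), provided the angle was small enough. Take for $I_1$ a small neighbourhood of $t_\alpha$.

**Step 3: a fold of least order.** Let $k$ be the least order of a tip of a fold of $p_t$ with parameter in $I_1$. By assumption, $4\le k\le\infty$.

Choose a fold with a tip of order $k$, and let $t_*\in I_1$ be its parameter. From now on $X,J,G,\psi$ denote its normal form, with $J\subset I_1$. If $k<\infty$, we take $X$ around this tip $x_0$, so small that $\psi^{(k)}\ne0$ on $X$.

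We use the branches $F_0,\dots,F_4$ associated with $q_1,\dots,q_4$ at $t_*$. The leaf $i0^\infty$ passes through $f^N(q_i)$. For an integer $n$, put $u_i=0^n\,i\,0^n$.

**Claim.** *For every large $n$, there are a word $w=u_{i_1}\cdots u_{i_l}0^n$ with $l\ge0$, a point $x_*\in X$, and sequences $\alpha_1,\dots,\alpha_4$, with $\alpha_i$ beginning with $w\,i\,0^n$, such that as $n\to\infty$,*
$$t_i:=\psi_{\alpha_i}(x_*)\to t_*,\qquad\frac{|\psi'_{\alpha_i}(x_*)|}{\inf|\partial_xA_w\,\partial_yB_w|}\to0.\tag{11}$$

For each $\alpha$ beginning with $0^n$ and ending in $0^\infty$, choose a point $x_\alpha$ where $\psi_\alpha$ is maximal. It gives a tip of a fold with parameter in $I_1$, so its order is at least $k$.

*Case $k<\infty$.* Take $w=0^n$, $\alpha_i=0^ni0^\infty$ and $x_*=x_0$. By (8) and (1),
$$\|\psi_{\alpha_i}-\psi\|_{C^k}=O(\lambda^{0.8n}).$$
We have $\psi_{\alpha_i}^{(k-1)}(x_{\alpha_i})=0=\psi^{(k-1)}(x_0)$, and $\psi^{(k)}\neq0$ on $X$. It follows that $|x_{\alpha_i}-x_0|=O(\lambda^{0.8n})$. The function $\psi'_{\alpha_i}$ vanishes to order at least three at $x_{\alpha_i}$, so
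$$|\psi_{\alpha_i}'(x_0)|=O(\lambda^{2.4n}).$$
Together with (8), this proves (11).

*Case $k=\infty$.* Fix $n$, and consider the $4^L$ sequences $u_{i_1}\cdots u_{i_L}0^\infty$. Divide $X$ into $\lfloor(4/3)^L/2\rfloor$ equal intervals. One of them contains $x_\alpha$ for more than $3^L$ of these sequences.

A set of words of length $L$ in which every prefix has at most three one-letter continuations has at most $3^L$ elements. Hence four of our sequences share an initial string $u_{i_1}\cdots u_{i_l}$ and continue with $u_1,u_2,u_3,u_4$ respectively. This defines $w$ and $\alpha_1,\dots,\alpha_4$. Put $x_*=x_{\alpha_1}$.

Each $\psi'_{\alpha_i}$ vanishes to infinite order at $x_{\alpha_i}$. The uniform $C^r$ bounds give
$$|\psi'_{\alpha_i}(x_*)|\le C_r(3/4)^{rL}\qquad\text{for every }r.$$
The denominator in (11) is at least $\kappa^{(2n+1)L}$. Choose $r$ with $(3/4)^r<\kappa^{2n+1}$, and then $L$ so large that the quotient is below $1/n$. Finally, $t_i\to t_*$, because $x_*$ maximizes $\psi_{\alpha_1}$ and all $\psi_{\alpha_i}$ converge uniformly to $\psi$. This proves the Claim.

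**Step 4: pulling back the stable sheet.** Fix a large integer $j_0$, independent of $n$. For a word $v$ beginning with $0^{j_0}$, the equation
$$B_v(x_*,y,t)=G(x_*,t)$$
has a unique solution $t=T_v(y)$ for each $y\in[-1,1]$. By Lemma 1(a), taking $j_0$ large makes $T_v$ as $C^3$-close as we wish to the constant $\psi(x_*)$, uniformly in $v$ and $x_*$. Define
$$R_v(y)=\frac{G_x-\partial_xB_v}{\partial_xA_v\,\partial_yB_v}\quad\text{evaluated at }(x_*,y,T_v(y)).\tag{12}$$
By (2), $R_v$ records the direction that $DF_v$ maps to the tangent of the graph of $G$.

Append a letter $i$ to $v$. With $\eta$ and $e$ as in (3), put $\varphi(y)=\eta(x_*,y,T_{vi}(y))$. Then $T_{vi}=T_v\circ\varphi$, and (3) gives
$$R_{vi}=a\cdot(R_v\circ\varphi)+b,\qquad a=\frac{e^2}{\partial_xA_i\,\partial_yB_i},\qquad b=\frac{-e\,\partial_xB_i}{\partial_xA_i\,\partial_yB_i}.$$
These triples are uniformly bounded in $C^3$, and $|a|$ is bounded away from zero. So is
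$$|\varphi'|=|\partial_yB_i/e+\partial_t\eta\cdot T_{vi}'|,$$
because $T'_{vi}$ is small. Thus Lemma 6(a) applies to every step.

Call a step *good* if $i=0$ and $v$ ends with $0^{j_0}$. In a good step $A_v$ is $C^4$-small, so the triple is $C^3$-close to one of the triples (9). For large $j_0$ it belongs to $\mathcal N$.

Put $w'=w0^N$, and build this word letter by letter, starting from $0^{j_0}$. The initial value $K(R_{0^{j_0}})$ is bounded independently of $n$. Steps that are not good occur in groups of $j_0+1$. The construction begins with a run of at least $n-j_0$ good steps, and each such group is followed by another such run.

If $K\le K_0$ before a group, then after it $K$ is bounded by a constant independent of $n$. For large $n$, Lemma 6(b) shows that $K\le K_0$ again at the end of the following run. The same holds at the end of the initial run. By induction,
$$K(R_{w'})\le K_0.\tag{13}$$

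**Step 5: the contradiction.** Work at the parameter $t_i$, and let
$$P_i=(x_*,Y_{\alpha_i}(x_*,t_i))=(x_*,G(x_*,t_i)).$$
The point $F_w^{-1}(P_i)$ lies on a leaf whose sequence begins with $i0^n$. Its first coordinate tends to zero, because $w$ ends with $0^n$. So this point converges to $f_{t_*}^N(q_i)$, and the tangent to its leaf converges to the tangent to $W^u(p_{t_*})$ there.

Pull back $N$ more times by $F_0$. Then
$$F_{w'}^{-1}(P_i)=(A_{w'}(x_*,y_i,t_i),\,y_i),\qquad y_i\to y(q_i(t_*)),$$
and the slope of the pulled-back leaf at this point tends to $s_i(t_*)$. By the definition of $T_{w'}$, we have $t_i=T_{w'}(y_i)$.

By (2), the pulled-back leaf has direction $(1,0)+r_i(\partial_yA_{w'},1)$, where
$$r_i=\frac{\partial_xY_{\alpha_i}-\partial_xB_{w'}}{\partial_xA_{w'}\,\partial_yB_{w'}}\quad\text{at }(x_*,y_i,t_i).$$
Since $\partial_yA_{w'}\to0$, we get $r_i\to s_i(t_*)$. Since $N$ is fixed, (7), (11) and (12) give $r_i-R_{w'}(y_i)\to0$. Hence
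$$\big(y_i,R_{w'}(y_i)\big)\longrightarrow\big(y(q_i(t_*)),\,s_i(t_*)\big),\qquad i=1,2,3,4.$$

By (13) and (∗), the first three limits imply $|R_{w'}(y_4)|\le H$ for large $n$. The fourth limit then contradicts (10). This proves Proposition 5 and Theorem A. ∎

## 6. Proof of Theorem B

We use three published results about a generic tangency of a dissipative saddle, with eigenvalues $0<\lambda<1<\sigma$, in a smooth family.

**(T1) Rescaling** [GST]. There are parameter intervals approaching the tangency parameter, and return maps defined near the tangency, that after changes of coordinates and parameter converge in $C^1$ on compact sets to
$$(X,Y)\mapsto(0,\mu-Y^2).$$
No non-resonance condition is needed.

**(T2) Attractors** [MV, BY, BV; see also WY, Theorem 9, and Ca, §3]. There is an integer $r_0$ with the following property. Suppose that $\lambda^i\sigma^j\ne1$ for all $i,j\ge1$ with $i+j\le r_0$. Then every neighbourhood of the tangency parameter contains a positive-measure set of parameters having a Hénon-like strange attractor near the orbit of tangency. This attractor carries an ergodic SRB measure whose basin has positive area.

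**(T3) Sinks** [Ro, PT]. Arbitrarily near the tangency parameter there are intervals in which a residual set of parameters has infinitely many sinks.

Theorem A and (T3) give part 2 of Theorem B. For part 1, the saddle given by Theorem A may be resonant. We deal with this by applying Theorem A a second time.

For $\mu\in[-0.1,1.9]$, the limit map in (T1) sends the box
$$|X|\le1,\qquad |Y|\le\tfrac12+\tfrac34\mu$$
into its interior. At $\mu=-0.1$ it is a contraction of the box. At $\mu=1.9$, the quadratic map has an expanding invariant Cantor set of positive entropy.

Take a return map close to the limit. The box is a trapping region for it, and its entropy in the box is zero at $\mu=-0.1$ and positive at $\mu=1.9$. Locally in the parameter, the box may be replaced by a fixed trapping region with the same maximal invariant set. Theorem A therefore gives a generic tangency for some saddle in the box.

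In the rescaled coordinates, the derivative of the return map has norm at most $5$. Its determinant has modulus at most an arbitrarily small $\varepsilon$. Let $m$ be a period of the new saddle for which its eigenvalues $\lambda'<1<\sigma'$ are positive. Then $\sigma'\le5^m$ and $\lambda'\sigma'\le\varepsilon^m$.

For $\varepsilon<5^{-r_0}$ we obtain $\lambda'\sigma'^{\,r_0}<1$. This excludes all the resonances in (T2), which now gives part 1. The resulting attractors lie in $\Lambda_t$, because orbits cannot leave $D$ and return. ∎

## 7. Applications

A smooth family of embeddings of a disc into its interior extends to a smooth family of diffeomorphisms of the sphere. Theorem B therefore gives the following.

**Corollary D.** *Every smooth family of area-contracting embeddings of a disc into its interior that passes from zero to positive entropy has strange attractors with SRB measures for a positive-measure set of parameters.*

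### The Hénon family

For small $|b|$, the next statement is due to Benedicks, Carleson and Young [BC, BY]. For polynomial maps, tangencies can also be obtained by complex methods [BS].

**Corollary E.** *For every $b$ with $0<|b|<1$, the map $f_a(x,y)=(a-x^2-by,\,x)$ has a strange attractor with an SRB measure for a positive-measure set of $a$.*

*Proof.* There are no bounded orbits for $a$ very negative, and the bounded orbits form a horseshoe for $a$ large [DN]. Fix a compact interval containing both kinds of parameters.

For large $R$, the square $D=[-R,R]^2$ contains all bounded orbits in its interior. Every orbit leaving $D$ enters the forward-invariant set $U=\{|x|>R,\ |x|\ge|y|\}$.

Let $\chi$ be an odd increasing diffeomorphism from $\mathbb R$ onto a bounded interval, equal to the identity on a sufficiently large interval. The map $(\chi\times\chi)\circ f_a$ agrees with $f_a$ on $D$, sends $U$ into itself, and embeds a large disc into its interior. Extend it to the sphere and apply Theorem B to $D$. ∎

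### The Rössler system

Consider
$$\dot x=-y-z,\qquad\dot y=x+0.2\,y,\qquad\dot z=0.2+z(x-c).$$
Let $P_c$ be the first-return map to $\{x=0,\ \dot x>0\}$, in the coordinates $(y,z)$. At $c=5.7$, it is smooth on
$$W=[-10.7,-2.7]\times[0.028,0.034]$$
and maps $W$ into its interior [KMWZ, Theorem 2; see also Ca, §8]. This persists for nearby $c$.

Caby asks whether tangency parameters accumulate at $5.7$, and notes that finitely many computations of tangencies cannot establish this. We show that the answer is yes unless the entropy is constant near $5.7$.

**Corollary F.** *Either $h_{\rm top}(P_c|W)$ is constant near $c=5.7$, or every neighbourhood of $5.7$ contains generic tangency parameters and a positive-measure set of parameters at which the flow has a strange attractor with an SRB measure.*

*Proof.* SRB measures of $P_c$ suspend to SRB measures of the flow [Ca, §3]. By Theorems A and B, it suffices to show that all periodic orbits through $W$ are dissipative for $c$ near $5.7$.

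On a periodic orbit, time averages satisfy $\langle x\rangle=-0.2\langle y\rangle$. The mean divergence is therefore $0.2-c-0.2\langle y\rangle$, which is negative if $y>-20$ along the orbit. Let $\mathcal K$ be the compact flow-invariant set generated by $\bigcap_nP_{5.7}^n(W)$. By upper semicontinuity of maximal invariant sets, it is enough to prove that $y>-20$ on $\mathcal K$.

Suppose not, and follow an orbit through a point of $\mathcal K$ where $y$ is minimal. At that point $x=-0.2y>0$. Let $\tau_0$ be the start of the maximal preceding time interval on which $x\ge0$. There are two possibilities at $\tau_0$:

- $\dot x>0$, and the orbit is in $W$;
- $x=\dot x=\ddot x=0$, which gives $-y=z=0.2/5.9$.

In both cases $y(\tau_0)\ge-10.7$ and $0<z(\tau_0)<0.04$. The coordinate $z$ remains positive afterwards.

Let $\tau_1>\tau_0$ be the first time at which $y=-20$. Then $\dot y(\tau_1)\le0$, so $x(\tau_1)\le4$. For $\tau\in[\tau_0,\tau_1]$,
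$$\int_\tau^{\tau_1}(x-5.7)=y(\tau_1)-y(\tau)-\int_\tau^{\tau_1}(0.2y+5.7)\le-1.7(\tau_1-\tau).$$
Variation of constants gives $z(\tau_1)\le0.04+0.2/1.7<0.2$.

On $[\tau_0,\tau_1]$ we have $\dot y\ge0.2y$ and $\dot z\ge-5.7z$. At times in this interval within $0.3$ of $\tau_1$, it follows that
$$y\le-20e^{-0.06}<-18,\qquad z\le0.2e^{1.71}<2.$$
Hence $\tau_0<\tau_1-0.3$, and $\dot x>16$ on $[\tau_1-0.3,\tau_1]$. This gives $x(\tau_1)>4.8$, a contradiction. ∎

## References

[AM] Z. Arai, K. Mischaikow, Rigorous computations of homoclinic tangencies, *SIAM J. Appl. Dyn. Syst.* 5 (2006).

[BC] M. Benedicks, L. Carleson, The dynamics of the Hénon map, *Ann. of Math.* 133 (1991).

[BCS] J. Buzzi, S. Crovisier, O. Sarig, Measures of maximal entropy for surface diffeomorphisms, *Ann. of Math.* 195 (2022).

[BS] E. Bedford, J. Smillie, Real polynomial diffeomorphisms with maximal entropy: tangencies, *Ann. of Math.* 160 (2004).

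[BT] M. Bronzi, A. Tahzibi, Homoclinic tangency and variation of entropy, arXiv:1011.2465.

[BV] M. Benedicks, M. Viana, Solution of the basin problem for Hénon-like attractors, *Invent. Math.* 143 (2001).

[BY] M. Benedicks, L.-S. Young, Sinai–Bowen–Ruelle measures for certain Hénon maps, *Invent. Math.* 112 (1993).

[Ca] T. Caby, Existence of SRB measures for some Rössler systems, arXiv:2611.23279.

[Co] P. Collins, Dynamics forced by surface trellises, *Contemp. Math.* 246 (1999).

[Da] G. Davis, Infinitely many coexisting sinks from degenerate homoclinic tangencies, *Trans. Amer. Math. Soc.* 323 (1991).

[DN] R. Devaney, Z. Nitecki, Shift automorphisms in the Hénon mapping, *Comm. Math. Phys.* 67 (1979).

[Du] R. Dujardin, Degenerate homoclinic bifurcations in complex dimension 2, arXiv:2306.08160.

[GST] S. Gonchenko, L. Shilnikov, D. Turaev, On dynamical properties of multidimensional diffeomorphisms from Newhouse regions: I, *Nonlinearity* 21 (2008).

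[Ka] A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, *Publ. Math. IHÉS* 51 (1980). See also the Supplement by A. Katok and L. Mendoza in A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge, 1995.

[KMWZ] T. Kapela, M. Mrozek, D. Wilczak, P. Zgliczyński, CAPD::DynSys: a flexible C++ toolbox for rigorous numerical analysis of dynamical systems, *Commun. Nonlinear Sci. Numer. Simul.* 101 (2021).

[MV] L. Mora, M. Viana, Abundance of strange attractors, *Acta Math.* 171 (1993).

[Ne] S. Newhouse, Continuity properties of entropy, *Ann. of Math.* 129 (1989).

[PS] E. Pujals, M. Sambarino, On homoclinic tangencies, hyperbolicity, creation of homoclinic orbits and variation of entropy, *Nonlinearity* 13 (2000).

[PT] J. Palis, F. Takens, *Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations*, Cambridge, 1993.

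[Ro] C. Robinson, Bifurcation to infinitely many sinks, *Comm. Math. Phys.* 90 (1983).

[Ta] F. Takens, Abundance of generic homoclinic tangencies in real-analytic families of diffeomorphisms, *Bol. Soc. Brasil. Mat.* 22 (1992).

[WY] Q. Wang, L.-S. Young, Strange attractors with one direction of instability, *Comm. Math. Phys.* 218 (2001).

[WZ] D. Wilczak, P. Zgliczyński, Computer assisted proof of the existence of homoclinic tangency for the Hénon map and for the forced damped pendulum, *SIAM J. Appl. Dyn. Syst.* 8 (2009).

[Yo] Y. Yomdin, Volume growth and entropy, *Israel J. Math.* 57 (1987).
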